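\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \emph{#2}\par\noindent}

\title{\bf\Large Normal limits for halving lines and $k$-sets\\ of random points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
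A $k$-edge of a planar point set is an ordered pair of its points with exactly $k$ of the others to its right. The $k$-edges are equinumerous with the $(k+1)$-sets, and halving lines are the central case. For $n$ independent uniform points in a convex body, we show that the number of $k$-edges is asymptotically normal as $k\to\infty$, uniformly in the body and in $n\ge 2k+2$, and we find its variance to first order. The ratio of variance to mean diverges at a rate that does not depend on the body. For halving lines it is asymptotic to $(\log n)/12$. The counts at nearby values of $k$ are jointly normal in the limit, with logarithmic correlations.
\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{MSC 2020 subject classifications: 60D05, 60F05, 52A22, 52C10}
\footnotetext{Key words and phrases: halving lines, $k$-sets, central limit theorem, variance asymptotics}}

\section{Introduction}
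Let $X_1,\dots,X_n$ be points of the plane, no three on a line. An ordered pair of them is a \emph{$k$-edge} when exactly $k$ of the points lie strictly to the right of the directed line it spans. We write $e_k$ for the number of $k$-edges. Two examples are classical. The $0$-edges are the sides of the convex hull. When $n$ is even and $k=(n-2)/2$, the $k$-edges are the \emph{halving lines}, each taken in both directions, so the number of halving lines is
\[
h_n=e_{(n-2)/2}/2 .
\]
In general $e_k$ equals the number of \emph{$(k+1)$-sets}, that is, of subsets of size $k+1$ that a line can separate from the other points. As $e_k=e_{n-2-k}$, it is enough to consider $k\le(n-2)/2$.

We study the distribution of $e_k$ when the points are independent and uniform in a convex body $K\subseteq\mathbb{R}^2$. For a random variable $U$ put $\widetilde U=(U-\E U)/\sqrt{\var U}$. With $N$ a standard normal variable, let
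\[
d_{\rm Kol}(\widetilde U,N)=\sup_{t\in\mathbb{R}}|\P(\widetilde U\le t)-\P(N\le t)| .
\]
For halving lines, Theorem~\ref{thm:main} below has the following consequence.

\begin{corollary}\label{cor:halving}
As $n\to\infty$ through even values, uniformly over all planar convex bodies $K$, the mean $\E h_n$ is of order $n$,
\[
\var h_n\sim\frac{\log n}{12}\,\E h_n\qquad\text{and}\qquad d_{\rm Kol}(\widetilde h_n,N)\to0 .
\]
If $K$ is centrally symmetric, then $\E h_n\sim 2n/3$ and $\var h_n\sim(n\log n)/18$.
\end{corollary}

The problem of counting $k$-sets goes back to \cite{Lov,ELSS}. The largest possible number of halving lines is at least $ne^{c\sqrt{\log n}}$ \cite{Toth} and at most $O(n^{4/3})$ \cite{Dey}, and a power saving in the upper bound is announced in \cite{OAI}. B\'ar\'any and Steiger \cite{BS} initiated the study of the random case, and showed that for uniform points in a convex body $\E e_k$ is of order $n$ when $k$ is proportional to $n$. Bounds on the expectation for other distributions are given in \cite{BS,Cla,CFS,LR}. Fluctuations are well understood for $k=0$. Groeneboom \cite{Gro} proved a central limit theorem for discs and polygons. Pardon \cite{Par11,Par12} extended it to all planar convex bodies and showed that $\var e_0$ has the order of $\E e_0$. Th\"ale \cite{Tha} recently obtained the optimal rate of convergence. When $k$ grows with $n$, to our knowledge neither the order of the variance nor a limit law was known for any $K$, even for halving lines in a disc.

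Our main result settles both questions for every sequence $k\to\infty$, with no assumption on the boundary of $K$ or on the relative sizes of $k$ and $n$. Write $\log^+t=\max(\log t,0)$.

\begin{theorem}\label{thm:main}
Fix $m\ge1$. Let the body $K$, the sample size $n$ and integers $k,k_1,\dots,k_m\le(n-2)/2$ vary along any sequence for which $k\to\infty$ and $k_i/k\to1$ for each $i$. Put
\[
\gamma_{ij}=\log^+\frac{k}{1+|k_i-k_j|}+\log^+\frac{k}{n-k_i-k_j}.
\]
Then
\[
\cov(e_{k_i},e_{k_j})=\frac{\E e_k}{12}\bigl(\gamma_{ij}+o(\log k)\bigr).
\]
If $\gamma_{ij}/\log k\to\Sigma_{ij}$ for all $i,j$, then the vector with coordinates
$(e_{k_i}-\E e_{k_i})/\sqrt{\E e_k(\log k)/12}$
converges in distribution to the centered normal law with covariance $\Sigma$. In particular, as $k\to\infty$, uniformly in $K$ and in $n\ge2k+2$,
\begin{equation}\label{eq:uniform}
\var e_k\sim\frac{\E e_k}{12}\Bigl(\log k+\log^+\frac{k}{n-2k}\Bigr)
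\qquad\text{and}\qquad d_{\rm Kol}(\widetilde e_k,N)\to0 .
\end{equation}
\end{theorem}

For instance, if $k\le n/3$ and $|k_1-k_2|=k^{t+o(1)}$ with $0\le t<1$, then the correlation of $e_{k_1}$ and $e_{k_2}$ tends to $1-t$. We do not obtain a rate of convergence, and we do not treat bounded $k$.

The results for $k=0$ rest on the fact that a new point changes the convex hull only locally. This is what permits the use of mixing in \cite{Par11}, and of the second order Poincar\'e inequalities of \cite{LPS} in \cite{Tha}. In our setting a new point destroys every $k$-edge that has it on its right, and for $k$ proportional to $n$ these can be a positive fraction of all $k$-edges. We use the method of moments instead. We subtract from $e_k$ a compensator of small variance, built from the line through the $(k+1)$st point in each direction. The difference is a sum over lines. In a product of such sums, each line that shares no sample point with another gains a small factor through cancellation. The terms that survive are those in which the lines form pairs that meet at a sample point at a small angle. The pairings produce Gaussian moments, and the integral over the angle produces the logarithm.

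It remains to fix notation. Area is denoted by $|\cdot|$. As $e_k$ is affine invariant, by John's theorem we may assume that $|K|=n$ and that $K$ has diameter $O(\sqrt n)$. Constants $c>0$, and those implied by $O(\cdot)$, $\lesssim$ and $\asymp$, depend at most on $m$. We always take $k$ sufficiently large.

A directed line $\ell$ meeting the interior of $K$ has an open \emph{cap} $C(\ell)$, the part of $K$ strictly to its right. We write $\ell=(\theta,a)$, where $\theta\in\mathbb{R}/2\pi\mathbb{Z}$ is the direction of the normal pointing into the cap and $a=|C(\ell)|$. The chord $\ell\cap K$ has length $L(\ell)$ and carries the uniform probability measure $\sigma_\ell$. We parametrize it linearly by $z\in[-1/2,1/2]$. Let $a(\theta,x)$ be the area of the cap with normal direction $\theta$ whose line passes through $x$. For fixed $\theta$ we have $dx=dz\,da$. For an ordered pair of points spanning $\ell$, the Blaschke--Petkantschin formula reads
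\begin{equation}\label{eq:BP}
dx\,dx'=L(\ell)^2(z'-z)_+\,dz\,dz'\,da\,d\theta ,
\end{equation}
and for fixed $x$ polar coordinates give $dx'=L(\ell)^2|z'-z|\,dz'\,d\theta$. Finally, let
\[
\nu(d\theta)=L(\theta,k)^2\,d\theta,\qquad T=\int\nu(d\theta),\qquad V=T\log k .
\]
The measure $\nu$ is Pardon's affine invariant measure \cite{Par11}, taken for caps of area $k$.

\section{Geometry of caps}\label{sec:geometry}
This section contains the geometric estimates that make our results uniform in $K$. Lemma~\ref{lem:two} describes two nearby lines, Lemma~\ref{lem:overlap} shows that distant caps overlap little, and Lemma~\ref{lem:three} bounds the portion of a chord that other caps can cover.

\begin{lemma}\label{lem:basic}
If a chord of length $L$ cuts a convex body into parts of areas $a_\pm$ and heights $h_\pm$, then $Lh_\pm\le2a_\pm$ and $\min(a_+,a_-)\le2L\min(h_+,h_-)$. Moreover, for $a,b\in(0,n)$,
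\begin{equation}\label{eq:concave}
\Bigl|\frac{L(\theta,a)^2}{L(\theta,b)^2}-1\Bigr|\le\frac{|a-b|}{\min(b,n-b)} .
\end{equation}
\end{lemma}
\begin{proof}
Each part contains a triangle of base $L$ and height $h_\pm$. The width parallel to the chord is a nonnegative concave function of the height, so it is at most $2L$ throughout the part of smaller height. This proves the first two claims. If $h$ is the height of a cap, then $da=L\,dh$, so $d(L^2)/da=2\,dL/dh$ is nonincreasing. Thus $L(\theta,\cdot)^2$ is nonnegative and concave on $(0,n)$, which implies \eqref{eq:concave}.
\end{proof}

By \eqref{eq:BP}, $\E e_k=\frac16\int\E L(\theta,nU)^2\,d\theta$, where $U$ has the Beta$(k+1,n-k-1)$ law; compare \cite{BS}. As $\E|nU-k|=O(\sqrt k)$, inequality \eqref{eq:concave} gives
\begin{equation}\label{eq:mean}
\E e_k=\bigl(1+O(k^{-1/2})\bigr)T/6 .
\end{equation}

Let $\cL$ be the set of lines $(\theta,a)$ with $k/2\le a\le3k/2$. Both sides of such a line have area at least $k/2$. Given $\ell\in\cL$, choose area preserving affine coordinates $(z,y)$ in which the chord is $[-1/2,1/2]\times\{0\}$ and the cap lies in $\{y>0\}$. By Lemma~\ref{lem:basic}, $K$ has points at heights $\pm k/4$, and after a shear these lie on a vertical line, which must meet the chord. Convexity then yields
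\begin{equation}\label{eq:frame}
\{|z|\le1/2-4|y|/k\}\subseteq K\subseteq\{|z|\le1/2+4|y|/k\}.
\end{equation}
We call these coordinates the \emph{frame} of $\ell$.

For a cap $C$ write $C^{+}=C$ and $C^{-}=K\setminus C$. For lines $\ell=(\theta,a)$ and $\ell'=(\theta',a')$ let
\[
d(\ell,\ell')=\min_{\epsilon=\pm}|C(\ell)\sd C(\ell')^\epsilon|,\qquad
A(\ell,\ell')=L(\ell)L(\ell')|\sin(\theta-\theta')| ,
\]
and let $\epsilon(\ell,\ell')$ be the minimizing sign, with $+$ in case of a tie. Note that $d\le3k$ on $\cL$. In the frame of $\ell$, the quantity $A(\ell,\ell')$ is the vertical extent of the chord of $\ell'$.

\begin{lemma}\label{lem:two}
Let $\ell,\ell'\in\cL$. In the frame of $\ell$, write $\ell'$ as $y=\alpha+\beta z$ and put $u=|\alpha|+|\beta|$, with $u=\infty$ if $\ell'$ is vertical. Let $H$ be the maximum of $|y|$ on the chord of $\ell'$. Then
\[
d(\ell,\ell')\asymp\min(k,u)\asymp\min(k,H).
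\]
There is an absolute constant $c_0\in(0,1/4)$ such that if $d(\ell,\ell')\le c_0k$, then with $\epsilon=\epsilon(\ell,\ell')$ and $a''=|C(\ell')^\epsilon|$, the set $C(\ell)\sd C(\ell')^\epsilon$ lies in $\{|y|\le H\}$, and
\begin{gather}
d(\ell,\ell')=\int_{-1/2}^{1/2}|\alpha+\beta z|\,dz+O(u^2/k),\qquad a-a''=\alpha+O(u^2/k),\label{eq:local1}\\
A(\ell,\ell')=(1+O(u/k))|\beta|,\qquad L(\ell')^2\,d\theta'=(1+O(u/k))\,d\beta,\label{eq:local2}\\
d(\ell,\ell')\asymp A(\ell,\ell')+|a-a''|.\label{eq:local3}
\end{gather}
Consequently, for fixed $\ell\in\cL$ and $a'\in[k/2,3k/2]$,
\begin{equation}\label{eq:growth}
\nu\{\theta':d(\ell,(\theta',a'))\le t\}\lesssim t\qquad\text{for }0<t\le c_0k .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:frame}, $H\le|\alpha|+|\beta|(1/2+4H/k)$, so $H\le2u$ when $u\le k/8$. Since $K$ contains the box $[-1/4,1/4]\times[-k/16,k/16]$,
\[
d(\ell,\ell')\ge\int_{-1/4}^{1/4}\min(|\alpha+\beta z|,k/16)\,dz\gtrsim\min(k,u),
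\]
and the box also gives $d\gtrsim k$ if $\ell'$ is vertical. If $H\le k/16$, then $K\cap\{|y|\le H\}$ has area at most $3H<k/2$. The two remaining parts of $K$ are convex and miss $\ell'$. They lie on opposite sides of $\ell'$, because each side has area at least $k/2$. Hence one of the two symmetric differences lies in the strip, and $d\le3H$. This proves the first display.

If $d\le c_0k$ with $c_0$ small, then $u/k$ is small. In the strip $\{|y|\le2u\}$ the boundary of $K$ lies within $O(u/k)$ of the lines $z=\pm1/2$, which gives \eqref{eq:local1}. It also shows that the chord of $\ell'$ is a translate of the vector $t(1,\beta)$ with $t=1+O(u/k)$. Thus $A=t|\beta|$. Also $L(\ell')^2d\theta'=t^2d\beta$, both sides being twice the area that this vector sweeps as it turns. This proves \eqref{eq:local2}, and \eqref{eq:local3} follows for small $c_0$. Each slope corresponds to two directions, so \eqref{eq:local2} and \eqref{eq:concave} give \eqref{eq:growth}.
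\end{proof}

The proof of Lemma~\ref{lem:two} works with any real number in $(0,n/2]$ in place of $k$. The next lemma is a form of the exponential decay of overlaps in \cite[Lemma 7.3]{Par11}, for which we include a short proof.

\begin{lemma}\label{lem:overlap}
We have $k\lesssim T\lesssim n$. For $0<b\le n/4$ and every $\theta$,
\[
\int\Bigl(\frac{|C(\theta,b)\cap C(\theta',b)|}{b}\Bigr)^{1/4}L(\theta',b)^2\,d\theta'\lesssim b .
\]
\end{lemma}
\begin{proof}
For $b\le n/2$ and $\theta'\in(\theta,\theta+\pi)$, let $C=C(\theta,b)$, $\ell'=(\theta',b)$, $I=|C\cap C(\ell')|$ and $q=\sigma_{\ell'}(C)$. A line that cuts off constant area turns instantaneously about the midpoint of its chord. The part of this chord in $C$ is an end segment, at the end where the cap loses area. Hence
\begin{equation}\label{eq:derivative}
\frac{dI}{d\theta'}=-\frac{q(1-q)}2L(\ell')^2 .
\end{equation}
As $I$ decreases from $b$ to $0$, the choice $b=k$ gives $T\gtrsim k$. The bound on the diameter gives $T\lesssim n$.

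Now let $b\le n/4$, and measure directions by $L(\theta',b)^2d\theta'$. By \eqref{eq:growth} with $b$ in place of $k$, those with $I\ge(1-c_0/2)b$ have measure $O(b)$. If $0<I<(1-c_0/2)b$, apply Lemma~\ref{lem:basic} to the convex sets $C$ and $K\setminus C$, cut by $\ell'$. Their parts inside $C(\ell')$ have height at most $2b/L(\ell')$. Therefore $\min(I,b-I)\le4qb$ and $b-I\le4(1-q)b$, so that $q(1-q)\gtrsim I/b$. By \eqref{eq:derivative}, $I$ decays exponentially at rate at least $c/b$. The other half circle is treated in the same way.
\end{proof}

Define $\omega(\theta,\theta')=|C(\theta,2k)\cap C(\theta',2k)|/k$ if $n\ge8k$, and $\omega\equiv1$ if $n<8k$. Then $\omega\le2$, and by Lemma~\ref{lem:overlap} and \eqref{eq:concave},
\begin{equation}\label{eq:omega}
\int\omega(\theta,\theta')^{1/4}\,\nu(d\theta')\lesssim k .
\end{equation}

\begin{lemma}\label{lem:three}
Let $\ell,\ell',\ell''\in\cL$, and let $\omega=\omega(\theta,\theta')$, where $\theta,\theta'$ are the directions of $\ell,\ell'$.
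\begin{enumerate}
\item[(a)] We have $\sigma_\ell(C(\ell'))\lesssim\omega^{1/2}$. If $d(\ell,\ell')\le c_0k$, then $\omega\gtrsim1$.
\item[(b)] If $D=C(\ell')\sd C(\ell'')^{\pm}$ has area $d(\ell',\ell'')$, then $d(\ell,\ell')\,\sigma_\ell(D)\lesssim|D|$.
\item[(c)] If the chords of $\ell$ and $\ell'$ meet, then $d(\ell,\ell')\lesssim\omega^{1/2}A(\ell,\ell')$.
\item[(d)] For $x$ in the interior of $K$, $\nu\{\theta:k/2\le a(\theta,x)\le3k/2\}\lesssim k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We may assume $n\ge8k$. In the frame of $\ell$, the set $K\cap\{y\ge-k/8\}$ has area less than $2k$, so it lies in $C(\theta,2k)$. In particular $C(\theta,2k)$ contains the rhombus on the left of \eqref{eq:frame}. Suppose $C(\ell')$ covers an end segment of the chord, of length $q$. Shrink the rhombus by the factor $q$ towards that end. The cap $C(\ell')$ contains the center of the small rhombus, and hence half of its area. Thus $k\omega\ge q^2k/16$. If $d(\ell,\ell')\le c_0k$, then $n\ge8k$ forces $\epsilon(\ell,\ell')=+$, so $k\omega\ge k/2-c_0k$.

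(b) We may assume $|D|\le c_0k$. In the frame of $\ell'$, Lemma~\ref{lem:two} shows that $|y|\lesssim|D|$ on $D$, while the maximum of $|y|$ on the chord of $\ell$ is $\gtrsim d(\ell,\ell')$. The claim follows since $y$ is affine along this chord.

(c) Here $H\le A$, so $d\lesssim A$. By (a), it remains to consider $n\ge8k$ and $d>c_0k$, in which case $A\gtrsim k$. Take the triangle spanned by the crossing point and the farther endpoint of each chord. Shrink it towards the crossing point by the factor $\delta=\min(1,k/(8A))$. The result has area at least $\delta^2A/8$ and lies in $\{|y|\le k/8\}$ in both frames. Hence $\omega\gtrsim k/A$, and $\omega^{1/2}A\gtrsim k\gtrsim d$.

(d) Let $\theta_1<\theta_2<\theta_1+\pi$ belong to the set in question. As $\theta$ runs from $\theta_1$ to $\theta_2$, the chord through $x$ sweeps the symmetric difference of the two caps, which has area at most $3k$. The swept area is at least $\frac14\int_{\theta_1}^{\theta_2}L(\theta,a(\theta,x))^2d\theta$. Apply this in each quarter of the circle, and use \eqref{eq:concave}.
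\end{proof}

\section{Joint probabilities of cap counts}\label{sec:fourier}
In this section we bound the probability that $m$ given caps contain prescribed numbers of sample points, along with certain signed averages of such probabilities. The result is Proposition~\ref{prop:kernel}. Lemma~\ref{lem:lattice} accounts for the size of the probability, and Lemma~\ref{lem:trace} for the cancellation in the averages.

Let $k,k_1,\dots,k_m$ be as in Theorem~\ref{thm:main}. Choose $w=o(k)$ with $w\ge k^{3/4}+\max_i|k_i-k|$, and put $W=[k-w,k+w]$. Consider lines $\ell_i=(\theta_i,a_i)$ with $a_i\in W$, for $1\le i\le m$. We abbreviate $C_i=C(\ell_i)$, $\sigma_i=\sigma_{\ell_i}$, $d_{ij}=d(\ell_i,\ell_j)$ and $\omega_{ij}=\omega(\theta_i,\theta_j)$. The \emph{mean lines} $\bar\ell_i=(\theta_i,k_i)$ determine
\[
\rho_{ij}=1+d(\bar\ell_i,\bar\ell_j),\qquad \epsilon_{ij}=\epsilon(\bar\ell_i,\bar\ell_j),\qquad A_{ij}=A(\bar\ell_i,\bar\ell_j),
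\]
\[
\varphi_{ij}=\omega_{ij}^{1/4}\rho_{ij}^{-1/2},\qquad \varphi_i=n^{-1/2}+\sum_{j\ne i}\varphi_{ij}.
\]
These quantities depend only on the directions. By \eqref{eq:concave}, $A(\ell_i,\ell_j)=(1+o(1))A_{ij}$. By \eqref{eq:growth} and \eqref{eq:omega},
\begin{equation}\label{eq:phi}
\int\varphi_{ij}\,\nu(d\theta_j)\lesssim\sqrt k\qquad\text{and}\qquad\int\varphi_{ij}^2\,\nu(d\theta_j)\lesssim\log k .
\end{equation}
To measure the displacement from the mean lines, put $\rho_{i0}=k$ and
\[
b_{i0}=a_i-k_i,\qquad b_{ij}=b_{i0}-\epsilon_{ij}b_{j0},\qquad\Delta=\max_{0\le j<i\le m}|b_{ij}|/\sqrt{\rho_{ij}} .
\]
For distinct $i,j\ge1$ we claim that
\begin{equation}\label{eq:compare}
|C_i\sd C_j^{\epsilon_{ij}}|\lesssim\rho_{ij}+|b_{ij}|\qquad\text{and}\qquad\rho_{ij}\lesssim(1+d_{ij})(1+\Delta)^2 .
\end{equation}
Passing to the mean lines changes symmetric differences by at most $4w=o(k)$, so this is clear if $\rho_{ij}\ge c_0k/2$. Otherwise \eqref{eq:local3} applies to both pairs of lines with the same sign, and the two values of $a-a''$ differ by $b_{ij}$. This gives the first bound. It also gives $\rho_{ij}\lesssim1+d_{ij}+\Delta\sqrt{\rho_{ij}}$, which implies the second.

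For $s=(s_0,\dots,s_m)\in\mathbb{R}^{m+1}$, and with $\norm{t}$ the distance from $t$ to $2\pi\mathbb{Z}$, define
\[
f_s=s_0+\sum_{j=1}^ms_j\1_{C_j}\qquad\text{and}\qquad B(s)=\int_K\norm{f_s(x)}^2\,dx .
\]

\begin{lemma}\label{lem:lattice}
For each $j$, choose $P_j$ among $\emptyset$ and the sets $C_l^\pm$ with $l<j$, so that $g_j=|C_j\sd P_j|$ is at most twice its smallest possible value. Then
\begin{equation}\label{eq:telescope}
f_s=\lambda_0+\sum_{j=1}^m\lambda_j(\1_{C_j}-\1_{P_j}),
\end{equation}
where $s\mapsto\lambda$ is an integer linear map of determinant one, and
\[
B(s)\gtrsim n\norm{\lambda_0}^2+\sum_{j=1}^mg_j\norm{\lambda_j}^2 .
\]
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Put $\lambda_m=s_m$. In the frame of $\ell_m$, every other line has $u\gtrsim g_m$ by Lemma~\ref{lem:two}, and $g_m\lesssim k$. So for a small constant $\delta$, the box $[-1/4,1/4]\times[-\delta g_m,\delta g_m]$ lies in $K$, and every other line meets it only over an interval of $z$ of length $O(\delta)$. Hence there is an interval of length $\gtrsim1$ over which the box meets no line except $\ell_m$. This yields two rectangles of area $\gtrsim g_m$ on which $f_s$ is constant, with values differing by $s_m$. Therefore $g_m\norm{\lambda_m}^2\lesssim B(s)$.

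The function $f'=f_s-\lambda_m(\1_{C_m}-\1_{P_m})$ has the same form as $f_s$ for the first $m-1$ lines, and $\int\norm{f'}^2\le2B(s)+2g_m\norm{\lambda_m}^2\lesssim B(s)$. Apply the induction hypothesis to $f'$. The resulting change of variables is triangular with unit diagonal.
\end{proof}

\begin{lemma}\label{lem:trace}
For every $i$ and $s$,
\[
\int\norm{f_s}\,d\sigma_i\lesssim(1+B(s))^{1/2}\Bigl(n^{-1/2}+\sum_{l\ne i}\omega_{il}^{1/4}(1+d_{il})^{-1/2}\Bigr).
\]
\end{lemma}
\begin{proof}
Relabel so that $i=m$. If $d_{ml}\le1$ for some $l<m$, then the right side is $\gtrsim1$ by Lemma~\ref{lem:three}(a), and there is nothing to prove. Otherwise choose each $P_j$ to minimize $g_j$, and put $D_j=C_j\sd P_j$. By Lemma~\ref{lem:lattice} it suffices to show that
\begin{equation}\label{eq:tracegoal}
\sigma_m(D_j)\lesssim g_j^{1/2}\sum_{l<m}\omega_{ml}^{1/4}d_{ml}^{-1/2}\qquad\text{for }1\le j\le m .
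\end{equation}
Note that $P_j=C_l^-$ implies $n-a_j-a_l\le g_j\le a_j$, so that $n<8k$ and $\omega\equiv1$.

If $j<m$ and $P_j=\emptyset$, then \eqref{eq:tracegoal} follows from Lemma~\ref{lem:three}(a), as $g_j\gtrsim k\gtrsim d_{mj}$. If $j<m$ and $P_j=C_l^\pm$, then parts (a) and (b) of that lemma give
\[
\sigma_m(D_j)\lesssim\max(\omega_{mj},\omega_{ml})^{1/2}\qquad\text{and}\qquad\sigma_m(D_j)\lesssim g_j/\max(d_{mj},d_{ml}),
\]
and we take the geometric mean. Finally, $C_m$ is disjoint from its chord, so $\sigma_m(D_m)=\sigma_m(P_m)$. This vanishes if $P_m=\emptyset$. If $P_m=C_l^\pm$, it is $\lesssim\omega_{ml}^{1/2}$, and $g_m=d_{ml}$.
\end{proof}

We now view the sample as a Poisson process conditioned on its size and apply Fourier inversion, a classical device; see \cite{Holst}. Let $\eta$ be a Poisson process of unit intensity on $K$, and let $\pi_n=\P(\eta(K)=n)\sim(2\pi n)^{-1/2}$. Suppose that we sum over $p\le2m$ distinct sample points, and require each $C_i$ to contain exactly $k_i$ sample points in all. The lines may depend on the $p$ points. In expectation, the positions $\mathbf{x}=(x_1,\dots,x_p)$ receive the Lebesgue density
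\begin{multline}\label{eq:inversion}
\pi_n^{-1}\,\P\Bigl(\eta(K)=n-p,\ \ \eta(C_i)+\sum_{l=1}^p\1_{C_i}(x_l)=k_i\text{ for all }i\Bigr)\\
=\frac1{(2\pi)^{m+1}\pi_n}\int_{[-\pi,\pi]^{m+1}}\Psi(s)\prod_{l=1}^pe^{\ii f_s(x_l)}\,ds ,
\end{multline}
because $\P(\eta(K)=n-p)/\pi_n=n(n-1)\cdots(n-p+1)/n^p$. Here
\[
\Psi(s)=\exp\Bigl(\int_K(e^{\ii f_s}-1-\ii f_s)\,dx+\ii\sum_{j=1}^ms_jb_{j0}\Bigr).
\]
Writing $f_s(z)$ for the value of $f_s$ at the point $z\in[-1/2,1/2]$ of the chord of $\ell_i$, let
\[
\Phi_i(s)=\frac12\iint|z-z'|\,e^{\ii f_s(z)+\ii f_s(z')}\,dz\,dz'-\frac16\int e^{\ii f_s(z)}\,dz .
\]
The two terms have equal mass, so $\Phi_i(0)=0$. For $F\subseteq\{1,\dots,m\}$, let $Q(F,\mathbf{x})$ be the right side of \eqref{eq:inversion} with the additional factor $\prod_{i\in F}\Phi_i(s)$ in the integrand.

\begin{proposition}\label{prop:kernel}
For any labeling of the lines, with $r_j=\min_{0\le l<j}\rho_{jl}$,
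\[
|Q(F,\mathbf{x})|\lesssim e^{-\sqrt\Delta/2}\prod_{j=1}^mr_j^{-1/2}\prod_{i\in F}\varphi_i .
\]
\end{proposition}
\begin{proof}
Let $(i,j)$ attain the maximum defining $\Delta$. Put $P=C_j^{\epsilon_{ij}}$, or $P=\emptyset$ if $j=0$. Let $\tau\in\mathbb{R}^{m+1}$ be the coefficient vector of
\[
f_\tau=\operatorname{sgn}(b_{ij})\,(\rho_{ij}+|b_{ij}|)^{-1/2}(\1_{C_i}-\1_P).
\]
Then $|f_\tau|\le1$, and $B(\tau)=\int f_\tau^2\lesssim1$ by \eqref{eq:compare}. Moreover
\[
\sum_{l=1}^m\tau_lb_{l0}=\frac{|b_{ij}|}{\sqrt{\rho_{ij}+|b_{ij}|}}\ge\frac\Delta{\sqrt{1+\Delta}}\ge\sqrt\Delta-1 .
\]
The integrand defining $Q$ is entire and $2\pi$-periodic in each variable, so we may replace $s$ by $s+\ii\tau$. We have
\[
\log|\Psi(s+\ii\tau)|=\int_K(e^{-f_\tau}\cos f_s-1+f_\tau)\,dx-\sum_{l=1}^m\tau_lb_{l0}\le O(1)-cB(s)-\sqrt\Delta .
\]
The factors belonging to the points $x_l$ stay bounded. For $l\in F$, equality of the two masses gives $|\Phi_l(s+\ii\tau)|\lesssim\int(\norm{f_s}+\norm{f_\tau})\,d\sigma_l$, and we apply Lemma~\ref{lem:trace} to both $s$ and $\tau$. By Lemma~\ref{lem:lattice}, with the $g_j$ minimal,
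\[
\int_{[-\pi,\pi]^{m+1}}(1+B(s))^{m/2}e^{-cB(s)}\,ds\lesssim n^{-1/2}\prod_{j=1}^m(1+g_j)^{-1/2}.
\]
The factor $n^{-1/2}$ cancels against $\pi_n$. Finally, by \eqref{eq:compare}, replacing each $1+d_{jl}$ by $\rho_{jl}$ and each $1+g_j$ by $r_j$ costs a power of $1+\Delta$, which the exponential absorbs.
\end{proof}

\section{Numbers of $k$-edges satisfy a central limit theorem}\label{sec:clt}
We first split $e_{k_i}$ into a main part and two remainders. Let $Z_i$ count the $k_i$-edges whose cap has area outside $W$. Let $U_i(\theta)$ be the $(k_i+1)$st smallest of the numbers $a(\theta,X_1),\dots,a(\theta,X_n)$, and define
\[
R_i=\frac16\int L(\theta,U_i(\theta))^2\,\1\{U_i(\theta)\in W\}\,d\theta,\qquad Y_i=e_{k_i}-Z_i-R_i .
\]

\begin{proposition}\label{prop:moments}
With the sum taken over the perfect matchings $\fm$ of $\{1,\dots,m\}$,
\[
\E\prod_{i=1}^mY_i=\sum_{\fm}\prod_{\{i,j\}\in\fm}\frac{T\gamma_{ij}}{72}+o(V^{m/2}).
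\]
\end{proposition}

\begin{lemma}\label{lem:remainders}
We have $\var Z_i+\var R_i\lesssim T$.
\end{lemma}

We deduce the main results from these two statements, and then prove the proposition. The lemma is proved in Section~\ref{sec:variance}.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:halving}]
Proposition~\ref{prop:moments} applies, with the same window $W$, to any finite list drawn from $k_1,\dots,k_m$ with repetitions. So $\E Y_i=o(\sqrt V)$ and $\E Y_iY_j=T\gamma_{ij}/72+o(V)$. If $\gamma_{ij}/\log k\to\Sigma_{ij}$, then all mixed moments of the $Y_i/\sqrt{V/72}$ converge to those of the centered normal law with covariance $\Sigma$, which is determined by its moments. By Lemma~\ref{lem:remainders}, $e_{k_i}-\E e_{k_i}-Y_i$ is $o(\sqrt V)$ in $L^2$. Together with \eqref{eq:mean}, this proves the first two assertions of the theorem.

For $m=1$ and $k_1=k$ we have $1\le\gamma_{11}/\log k\le2$. Thus every sequence of triples $(K,n,k)$ with $k\to\infty$ has a subsequence along which $\widetilde e_k$ converges to $N$, and \eqref{eq:uniform} follows. For $k=(n-2)/2$ we have $\gamma_{11}\sim2\log n$, and $T\asymp n$ by Lemma~\ref{lem:overlap}. If $K$ is centrally symmetric, then the chords that bisect its area pass through the center. Hence $\int L(\theta,n/2)^2d\theta=8n$, and $T\sim8n$. This gives the corollary.
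\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moments}]
The variable $e_{k_i}-Z_i$ is a sum over ordered pairs of sample points. The variable $R_i$ is a sum over single sample points of an integral over the lines through that point, with weight $L^2d\theta/6$. In both cases the line $\ell_i$ is required to have $a_i\in W$ and exactly $k_i$ sample points in its cap. Expand $\prod_iY_i$, calling $i$ an \emph{edge} or a \emph{pivot} according as $e_{k_i}-Z_i$ or $-R_i$ is chosen. Then split the sums according to which sample points coincide.

Join two indices when they share a point. Call an index \emph{free} if it is isolated, and call the other connected components \emph{clusters}. Let $F$ be the set of free indices. For each $i\in F$, add the edge and pivot contributions and integrate over the positions of their points on the chord. By \eqref{eq:BP}, this produces the factor $\Phi_i$ and the measure $L(\ell_i)^2d\theta_i\,da_i$. Thus $\E\prod_iY_i$ is a sum of $O(1)$ \emph{terms}. Each is a signed integral of $Q(F,\mathbf{x})$ over the points $\mathbf{x}$ of the clusters, the directions of their pivots, and the free lines, restricted to $a_1,\dots,a_m\in W$.

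\step{1}{A term is $o(V^{m/2})$ unless each cluster consists of two indices sharing exactly one point.}
Relabel so that each cluster is an interval, each of its indices after the first shares a point with an earlier one, and the free indices come last. Generate the lines in this order. Up to a constant, the measure of integration is dominated by the following one.
\begin{itemize}
\item A free index, or the first index of a cluster, has line distributed as $\nu(d\theta)\,da$.
\item An edge between two points already placed brings no new variable.
\item Any other index has exactly one point already placed. Its line passes through this point, with direction distributed as $\nu(d\theta)$.
\item New points are placed independently and uniformly on their chords.
\end{itemize}
Let $j^*\in\{0,\dots,j-1\}$ attain the minimum defining $r_j$, and put
\[
\kappa_j=r_j^{-1/2}\bigl(1+|b_{jj^*}|/\sqrt{r_j}\bigr)^{-2}.
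\]
This depends only on the first $j$ lines. It satisfies $\kappa_j\le1$, and $\int\kappa_j\,da_j\le2$ for fixed $\theta_j$ and fixed earlier lines. By Proposition~\ref{prop:kernel},
\begin{equation}\label{eq:majorant}
|Q(F,\mathbf{x})|\lesssim(1+\Delta)^{-2m}\prod_{j=1}^m\kappa_j\prod_{i\in F}\varphi_i .
\end{equation}
If $i,j$ are the first two indices of a cluster, then their chords meet. By \eqref{eq:compare} and Lemma~\ref{lem:three}(a),(c),
\begin{equation}\label{eq:crossing}
(1+\Delta)^{-2}\lesssim(1+d_{ij})/\rho_{ij}\lesssim(1+A_{ij})\varphi_{ij}^2 .
\end{equation}
In \eqref{eq:majorant}, use \eqref{eq:crossing} once for each cluster whose first two indices share exactly one point, and discard the remaining powers of $1+\Delta$. We integrate in reverse order. Each bound below is uniform in the earlier variables.

We begin with the free indices. Integrating their areas removes their factors $\kappa_i$. In the expansion of $\prod_{i\in F}\varphi_i$, each $i\in F$ selects either $n^{-1/2}$ or some $\varphi_{ij}$, which we draw as an arrow from $i$ to $j$. A free index that receives no arrow can be integrated out. By \eqref{eq:phi} this costs $Tn^{-1/2}$ or $O(\sqrt k)$, and both are $O(\sqrt T)=o(\sqrt V)$. After repeating this as long as possible, we are left with disjoint cycles in $F$. A cycle of length $q\ge2$ costs
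\begin{equation}\label{eq:cost}
O\bigl(T\,k^{(q-2)/2}\log k\bigr).
\end{equation}
Indeed, by the Cauchy--Schwarz inequality and \eqref{eq:phi}, one of its indices can be integrated at cost $O(\log k)$, leaving a path with $q-2$ arrows. Since $k=o(V)$, the bound \eqref{eq:cost} is $O(V)$ for $q=2$ and $o(V^{q/2})$ for $q\ge3$.

Now take a cluster of size $q$, and an index $j$ in it that comes third or later. If it brings no new variable, use $\kappa_j\le1$. Otherwise use
\[
\kappa_j\le r_j^{-1/2}\lesssim k^{-1/2}+\sum_{1\le l<j}\varphi_{jl},
\]
which holds by Lemma~\ref{lem:three}(a). Lemma~\ref{lem:three}(d) and \eqref{eq:phi} then show that $j$ costs $O(\sqrt k)$.

There remain the first two indices $i<j$. Suppose they share exactly one point $x$. For fixed $\ell_i$ and $\theta_j$, as $x$ moves along the chord of $\ell_i$ we have $|da_j/dz|=A(\ell_i,\ell_j)\asymp A_{ij}$. Hence $\int\kappa_j\,\sigma_i(dx)\lesssim(1+A_{ij})^{-1}$. Combined with \eqref{eq:crossing} this leaves $\varphi_{ij}^2$. Integrating over $a_i$, $\theta_j$ and $\theta_i$ now costs $O(T\log k)$, so the cluster obeys the bound \eqref{eq:cost}. If instead $i$ and $j$ share two points, then together they cost $O(T)$, and the cluster costs $o(V^{q/2})$. This completes the step.

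\step{2}{Reduction to well separated pairs.}
In the remaining terms, the clusters form a perfect matching $\fn$ of the complement of $F$. Write the sum of all terms with a given $\fn$ as $\int I_\fn\,d\nu^m$, where $I_\fn$ is a function of $\theta_1,\dots,\theta_m$. Performing the integrations of Step~1 with the directions held fixed shows that
\[
|I_\fn|\lesssim\prod_{\{i,j\}\in\fn}\varphi_{ij}^2\prod_{i\in F}\varphi_i .
\]
Step~1 also shows that, apart from summands with integral $o(V^{m/2})$, the right side is the sum of $\prod_{\{i,j\}\in\fm}\varphi_{ij}^2$ over the perfect matchings $\fm\supseteq\fn$ of $\{1,\dots,m\}$. This proves the proposition for odd $m$.

Let $J_{ij}=|k_i-k_j|$ if $\epsilon_{ij}=+$, and $J_{ij}=n-k_i-k_j$ if $\epsilon_{ij}=-$. Comparing areas shows that $\rho_{ij}\ge1+J_{ij}$. Put $\Lambda=\log k$, and let $\Omega_\fm$ be the set of direction vectors for which
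\begin{align}
\Lambda(1+J_{ij})\le\rho_{ij}&\le k/\Lambda^2&&\text{for }\{i,j\}\in\fm,\label{eq:matched}\\
\rho_{ij}&\ge k/\Lambda&&\text{for all other pairs }i\ne j.\label{eq:unmatched}
\end{align}
These sets are disjoint. By \eqref{eq:growth} and \eqref{eq:omega}, the integral of $\varphi_{ij}^2\,\nu(d\theta_j)$ over the set where \eqref{eq:matched} fails is $O(\log\Lambda)=o(\log k)$. If \eqref{eq:unmatched} fails for $\{i,j\}$, integrate first over the partner of $j$ and then over $\theta_j$. By \eqref{eq:growth}, the second integration costs $O(k/\Lambda)=o(T)$ instead of $T$. So $\prod_\fm\varphi_{ij}^2$ has integral $o(V^{m/2})$ outside $\Omega_\fm$, and
\begin{equation}\label{eq:reduced}
\E\prod_{i=1}^mY_i=\sum_\fm\sum_{\fn\subseteq\fm}\int_{\Omega_\fm}I_\fn\,d\nu^m+o(V^{m/2}).
\end{equation}

\step{3}{Uniformly on $\Omega_\fm$, the product $I_\fn\prod_{\{i,j\}\in\fm}A_{ij}$ tends to $12^{-m}$ if $\fn=\fm$, and to $0$ if $\fn\subsetneq\fm$.}
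It suffices to prove this along some subsequence of any given sequence of points of $\Omega_\fm$. Relabel so that $\fm$ consists of the pairs $\{j-1,j\}$ with $j$ even, and define $r_j$ and $j^*$ for this labeling. For odd $j$ we have $k/\Lambda\le r_j\le k$. For even $j$ we have $j^*=j-1$ and $\Lambda\le r_j\le k/\Lambda^2$. Let $P_j=C_{j^*}^{\epsilon_{jj^*}}$, or $P_j=\emptyset$ if $j^*=0$, and put $D_j=C_j\sd P_j$ and $g_j=|D_j|$. Substitute
\[
v_j=b_{jj^*}/\sqrt{r_j},\qquad\text{so that}\qquad da_1\cdots da_m=\prod_{j=1}^m\sqrt{r_j}\,dv_j .
\]

Fix $v\in\mathbb{R}^m$. Then $a_j-k_j=O(\sqrt k)$ for all $j$, with a constant depending on $v$, so eventually $a_j\in W$. It also follows that $d_{jl}\sim\rho_{jl}$ for unmatched pairs, and that $g_j\sim r_j$ for odd $j$.

For even $j$, apply Lemma~\ref{lem:two} to the pair $\ell_{j-1},\ell_j$ and to the corresponding mean lines. In both cases $|a-a''|\le J_{j-1,j}+O(\sqrt{r_j})=o(r_j)$. By \eqref{eq:local3} we get $A_{j-1,j}\asymp r_j$, and both distances are of order $r_j=o(k)$. Now \eqref{eq:local1} and \eqref{eq:local2} give $\alpha=o(r_j)$, $|\beta|\sim A_{j-1,j}$, and
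\begin{equation}\label{eq:quarter}
g_j\sim r_j\sim A_{j-1,j}/4 .
\end{equation}
They also show that the two chords cross at $z=-\alpha/\beta=o(1)$. By symmetry this holds on either chord. In particular the sets $P_j$ are eventually admissible in Lemma~\ref{lem:lattice}.

With $\lambda$ as in \eqref{eq:telescope}, put $\xi_0=\lambda_0\sqrt n$ and $\xi_j=\lambda_j\sqrt{r_j}$. Then
\[
f_s=\sum_{j=0}^m\xi_j\psi_j,\qquad\text{where}\quad\psi_0=n^{-1/2}\quad\text{and}\quad\psi_j=r_j^{-1/2}(\1_{C_j}-\1_{P_j}),
\]
and $\sum_{j\ge1}s_jb_{j0}=\sum_{j\ge1}\xi_jv_j$. Each $\psi_j$ tends to zero uniformly, and its norm in $L^2(K)$ tends to one.

We claim that along a subsequence the Gram matrix of the $\psi_j$ has a limit $\Gamma$ that does not depend on $v$. For odd $j$, replacing $v$ by $0$ changes $\psi_j$ by $o(1)$ in $L^2(K)$. So it is enough to show that for even $j$ the function $\psi_j$ is asymptotically orthogonal to every other $\psi_l$. If $l$ is zero or odd, then $|\psi_l|\le\sqrt{\Lambda/k}$, and the inner product is $O(\Lambda^{-1/2})$. Let $l\ne j$ be even. By Lemma~\ref{lem:two}, $D_j$ is covered by the chords $(\theta_j,a)$ with $|a-a_j|\lesssim r_j$. These lines are at distance $\gtrsim k/\Lambda$ from $\ell_l$, so by Lemma~\ref{lem:three}(b) each chord gives $D_l$ mass $O(r_l\Lambda/k)$. The inner product is therefore $O(\sqrt{r_jr_l}\,\Lambda/k)=O(1/\Lambda)$. This proves the claim. We have $\Gamma_{00}=1$, and $\Gamma$ is positive definite by Lemma~\ref{lem:lattice}.

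For fixed $\xi$, it follows that $e^{\ii f_s}\to1$ uniformly on $K$, and that
\[
\Psi(s)\to\exp\Bigl(-\frac12\xi^{\mathsf T}\Gamma\xi+\ii\sum_{j=1}^m\xi_jv_j\Bigr).
\]
Suppose next that $i$ belongs to a pair $\{j-1,j\}\in\fm\setminus\fn$. As $\int|z-z'|\,dz'=1/4+z^2$,
\[
\Phi_i(s)=\ii\int\Bigl(\frac1{12}+z^2\Bigr)f_s(z)\,dz+o\Bigl(\int|f_s|\,d\sigma_i\Bigr).
\]
For $l\ne j$ we have $\sqrt{r_j}\int|\psi_l|\,d\sigma_i\to0$, by the uniform bound on $\psi_l$ if $l$ is zero or odd, and by Lemma~\ref{lem:three}(b) if $l$ is even. On the chord of $\ell_i$, the function $\sqrt{r_j}\,\psi_j$ is constant on each side of the crossing point. Its two values lie in $\{0,\pm1\}$ and depend only on the directions. As the crossing point tends to the midpoint, along a further subsequence $\sqrt{r_j}\,\Phi_i(s)\to\ii\,t_i\xi_j$, for a constant $t_i$ that does not depend on $v$.

Let $p_\Gamma$ be the centered normal density on $\mathbb{R}^{m+1}$ with covariance $\Gamma$. Write $Q$ as an integral over $\lambda\in[-\pi,\pi]^{m+1}$. Since $|\Psi|\le e^{-cB}$, Lemmas~\ref{lem:lattice} and~\ref{lem:trace} justify dominated convergence in $\xi$. Uniformly in $\mathbf{x}$, we obtain
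\begin{equation}\label{eq:limit}
Q(F,\mathbf{x})\prod_{j=1}^m\sqrt{r_j}\prod_{\{j-1,j\}\in\fm\setminus\fn}r_j\ \longrightarrow\ \sqrt{2\pi}\prod_{\{j-1,j\}\in\fm\setminus\fn}\Bigl(t_{j-1}t_j\frac{\partial^2}{\partial v_j^2}\Bigr)\,p_\Gamma(0,v).
\end{equation}
By Proposition~\ref{prop:kernel}, the left side is $O(\exp(-\frac12\max_j|v_j|^{1/2}))$ whenever all $a_j\in W$, so we may integrate \eqref{eq:limit} over $v$. If $\fn\ne\fm$, the limit is a derivative in $v$ and has integral $0$. If $\fn=\fm$, it has integral $1$, because $\Gamma_{00}=1$.

It remains to account for the weights of the points. For $\{i,j\}\in\fn$, the shared point $x$ is the crossing point of the two chords, and $dx=da_i\,da_j/A(\ell_i,\ell_j)$. Let $z$ be its position on the chord of $\ell_i$. If $i$ is an edge, then its other endpoint, which may precede or follow $x$, has total weight $(1/4+z^2)L(\ell_i)^2d\theta_i$. If $i$ is a pivot, it has weight $-L(\ell_i)^2d\theta_i/6$. These weights are $O(1)\,\nu(d\theta_i)$, and for fixed $v$ their sum is $(1/12+o(1))\,\nu(d\theta_i)$. The same holds for $j$. Together with \eqref{eq:quarter} and \eqref{eq:limit}, this completes the step.

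\step{4}{Integration over the directions.}
Under \eqref{eq:matched} we have $A_{ij}^{-1}\asymp\varphi_{ij}^2$. So by \eqref{eq:reduced}, Step~3 and \eqref{eq:phi},
\[
\E\prod_{i=1}^mY_i=\sum_\fm\int_{\Omega_\fm}\prod_{\{i,j\}\in\fm}\frac1{144A_{ij}}\,d\nu^m+o(V^{m/2}).
\]
As in Step~2, dropping the conditions \eqref{eq:unmatched} changes this by $o(V^{m/2})$, and the integral then factors over the pairs.

Fix $\theta_i$ and the sign $\epsilon_{ij}$, and parametrize $\theta_j$ by the slope $\beta$ in the frame of $\bar\ell_i$. When $|\beta|+J_{ij}=o(k)$, the line $\bar\ell_j$ arises from $y=\beta z$ by a parallel shift across area at most $J_{ij}+O(\beta^2/k)$. Lemma~\ref{lem:two} then gives
\[
\rho_{ij}\asymp1+|\beta|+J_{ij},\qquad A_{ij}\sim|\beta|,\qquad\nu(d\theta_j)=(1+o(1))\,d\beta .
\]
Thus \eqref{eq:matched} is the range $\Lambda(1+J_{ij})\le|\beta|\le k/\Lambda^2$, up to constant factors in the endpoints. The integral of $A_{ij}^{-1}\nu(d\theta_j)$ over it is $2\log^+(k/(1+J_{ij}))+o(\log k)$. Summing over the two signs and integrating over $\theta_i$, each pair contributes $2T\gamma_{ij}/144+o(V)$, as required.
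\end{proof}

\section{Variance upper bounds}\label{sec:variance}
In this section we prove Lemma~\ref{lem:remainders}. We use the Efron--Stein inequality \cite{ES}, which Reitzner \cite{Rei} applied to random polytopes, in the following form \cite[Theorem 3.1]{BLM}. If $S$ is a square integrable function of independent variables $X_1,\dots,X_n$, and $S^{(l)}$ is any square integrable function of the variables other than $X_l$, then
\begin{equation}\label{eq:ES}
\var S\le\sum_{l=1}^n\E(S-S^{(l)})^2 .
\end{equation}
We take $S^{(l)}$ to be $S$ computed without $X_l$, with $K$, $W$ and $k_i$ unchanged.

\begin{proof}[Proof of Lemma~\ref{lem:remainders}]
Let $b$ range over $2k,4k,8k,\dots$, and define
\[
M_b(\theta)=\sup_{0<a<\min(b,n)}L(\theta,a)^2,\qquad G_b(x)=\int\1\{a(\theta,x)\le b\}M_b(\theta)\,d\theta .
\]
Then
\begin{equation}\label{eq:G}
\int M_b\,d\theta\lesssim bT/k\qquad\text{and}\qquad\int_KG_b^2\,dx\lesssim b^3T/k .
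\end{equation}
The first bound follows from \eqref{eq:concave}. If $b\le n/4$, then $M_b\le2L(\cdot,b)^2$. Expanding the square and applying Lemma~\ref{lem:overlap} then gives $\int G_b^2\lesssim b^2\int M_b$. If $b>n/4$, the second bound follows from $G_b\lesssim n$ and $T\gtrsim k$.

Consider $Z_i$ first. Call a $k_i$-edge or $(k_i+1)$-edge \emph{bad} if its cap has area outside $W$. Then $|Z_i-Z_i^{(l)}|$ is at most the number of bad edges whose closed cap contains $X_l$. Such a cap contains at most $k_i+3$ sample points. So by \eqref{eq:ES}, $\var Z_i$ is at most $k_i+3$ times the expected number of ordered pairs of bad edges whose closed caps have a sample point in common.

Group these pairs by the smallest $b$ that bounds both areas. There are four cases. The edges may have the same endpoints, or share exactly one endpoint. If they share none, then an endpoint of one lies in the cap of the other, or a fifth point lies in both caps. By \eqref{eq:BP} and the polar formula following it, the Lebesgue measure of such configurations of points is at most a constant times
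\[
b\int M_b,\qquad\int G_b^2,\qquad b\int G_b^2,\qquad b^2\int G_b^2 ,
\]
respectively. All four are $O(b^5T/k)$ by \eqref{eq:G}. Let $a$ be the larger of the two areas. As $a\notin W$ we have $|a-k_i|\ge k^{3/4}$, and $a>b/2$ if $b\ge4k$. Given the configuration, Chernoff's bound shows that the edge of area $a$ is bad with probability $O(e^{-c\sqrt b})$. Hence
\[
\var Z_i\lesssim T\sum_bb^5e^{-c\sqrt b}\lesssim T .
\]

Next write $R_i=\frac16\int\chi_\theta(U_i(\theta))\,\nu(d\theta)$, where $\chi_\theta(a)=\1_W(a)L(\theta,a)^2/L(\theta,k)^2$. By \eqref{eq:concave}, $\chi_\theta$ is bounded and has Lipschitz constant $O(1/k)$ on $W$. The numbers $a(\theta,X_l)$ for $l<n$ are independent and uniform on $(0,n)$. Let $U'$ and $U''$ be the $k_i$th and $(k_i+1)$st smallest of them. Inserting $X_n=x$ moves $U_i(\theta)$ from $U''$ to a point of $[U',U'']$, and does not move it unless $a(\theta,x)<U''$.

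We have $\E(U''-U')^2=O(1)$, and both variables lie in $W$ except with probability $O(e^{-c\sqrt k})$. So the change in $\chi_\theta(U_i(\theta))$ has $L^2$ norm $O(1/k)$. If $a(\theta,x)>b/2$ with $b\ge4k$, this norm is $O(e^{-cb})$ by Chernoff's bound. Minkowski's inequality gives
\[
\E\bigl[(R_i-R_i^{(n)})^2\bigm|X_n=x\bigr]^{1/2}\lesssim k^{-1}G_{2k}(x)+\sum_{b\ge4k}e^{-cb}G_b(x).
\]
Since $|K|=n$, inequality \eqref{eq:ES} bounds $\var R_i$ by the integral over $K$ of the square of the left side. By \eqref{eq:G} this is $O(T)$.
\end{proof}

\end{document}
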